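\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\Top}{top}
\DeclareMathOperator{\dep}{dp}
\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\Dim}{\underline{\dim}\,}
\newcommand{\ol}{\overline}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{conj}[theorem]{Conjecture}
\newtheorem{introthm}{Theorem}
\theoremstyle{definition}
\newtheorem{defin}[theorem]{Definition}

\title{Quasiparabolic weak orders of Coxeter groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
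Dyer attached a version of weak order to each \emph{quasiparabolic} set of roots of a Coxeter group, and conjectured that it is always a complete lattice. We prove this lattice property for all standard parabolic sets in all Coxeter groups of finite rank. We then show that the conjecture in its full form holds for a Coxeter group exactly when each irreducible component is finite or infinite dihedral. We also disprove Dyer's conjecture on closures of unipodal sets.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Biclosed sets of roots}
Let $(W,S)$ be a Coxeter system of finite rank, with root system $\Phi=\Phi^+\sqcup\Phi^-$. A set of roots is \emph{closed} if it contains every root which is a nonnegative combination of two of its elements; we write $\ol U$ for the smallest closed set containing $U$. If $\Lambda$ is closed, a subset $\Gamma\subseteq\Lambda$ is \emph{coclosed in $\Lambda$} if $\Lambda\setminus\Gamma$ is closed, and \emph{biclosed in $\Lambda$} if it is both closed and coclosed. Let $\B(\Lambda)$ be the set of biclosed subsets of $\Lambda$, ordered by inclusion. The poset $\B(\Phi^+)$ is the \emph{extended weak order}; its finite elements form the weak order on $W$.

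\begin{defin}
A closed set $\Lambda\subseteq\Phi$ is \emph{quasiparabolic} if $\Lambda\cup-\Lambda=\Phi$, and is a \emph{closed quasipositive system} if this union is disjoint. The \emph{standard parabolic} sets are $\Lambda_J\coloneqq\Phi^+\cup\Phi_J$ for $J\subseteq S$, where $\Phi_J$ is the root system of $W_J=\langle J\rangle$.
\end{defin}

\begin{conj}[Dyer {\cite[\S2.5]{Dyer19}}]
\label{conj}
Let $\Lambda$ be quasiparabolic, let $\Psi=\Lambda\cap-\Lambda$, and write $\tau(\Gamma)=\Gamma\cap\Psi$. Then:
\begin{itemize}
\item[(a)] $\B(\Lambda)$ is a complete ortholattice, in which joins are closures of unions and the orthocomplement is $\Gamma\mapsto\Lambda\setminus\Gamma$;
\item[(b)] $\tau:\B(\Lambda)\to\B(\Psi)$ is a morphism of complete ortholattices, equivariant for the reflection group of $\Psi$;
\item[(c)] if $U$ is coclosed in $\Lambda$, then $\ol U$ is biclosed in $\Lambda$;
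\item[(d)] $\tau(\ol U)=\ol{\tau(U)}$ for all $U\subseteq\Lambda$.
\end{itemize}
\end{conj}

\subsection{The lattice property}
Dyer records Conjecture~\ref{conj} as open for finite groups once $\Lambda=\Lambda_J$ with $|J|\geq2$, and as open for every infinite irreducible group other than the infinite dihedral group \cite[\S\S2.5, 2.8]{Dyer19}. Our first theorem treats the standard parabolic sets.

\begin{introthm}[Proven as Theorem~\ref{thm:parabolic}]
\label{intro:parabolic}
Parts \textup{(a)}, \textup{(b)} and \textup{(d)} of Conjecture~\ref{conj} hold for $\Lambda_J$, for every $W$ and every $J\subseteq S$.
\end{introthm}

Our second theorem decides the full conjecture for each Coxeter group.

\begin{introthm}[Proven as Theorem~\ref{thm:classification}]
\label{intro:classification}
Conjecture~\ref{conj} holds for all quasiparabolic $\Lambda\subseteq\Phi$ if and only if every irreducible component of $W$ is finite or infinite dihedral. For every other $W$ there is a closed quasipositive system $\Lambda$ for which $\B(\Lambda)$ is not a lattice.
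\end{introthm}

One special case is left undecided. We reduce part (c) for $\Lambda_J$ to part (c) for $\Phi^+$ (Theorem~\ref{thm:reduction}), but we do not prove the latter for general infinite $W$.

\subsubsection{Earlier work}
Dyer \cite{Dyer19} proved that the \emph{finite} biclosed subsets of $\Lambda_J$ form a meet semilattice when $|J|\leq1$; Theorem~\ref{intro:parabolic} removes the restriction on $J$. Later work has concentrated on $\Lambda=\Phi^+$. There the lattice property was proven in affine type by Barkley and Speyer \cite{BS}, and in rank three by Barkley, Defant, Hersh, McCammond, McConville and Speyer \cite{BDH25,BDH26}. Theorem~\ref{intro:classification} shows that, for irreducible groups of rank at least three, their results in infinite type do not survive an arbitrary change of positive system. Our counterexamples are modelled on the theorem of Bj\"orner, Edelman and Ziegler \cite{BEZ} that a poset of regions can be a lattice only if its base region is simplicial.

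\subsubsection{Semilattice quotients}
Theorem~\ref{intro:parabolic} rests on the fact that every closed subset of $\Phi^+$ has a \emph{largest} biclosed subset. Our proof of this resembles the method Gaetz \cite{Gaetz} used for the 1-skeleton posets of Bruhat interval polytopes. One presents the poset as a quotient of a known lattice, controls how the attached sets of roots change across a single edge, and shows that each class has a top element depending monotonically on the class. Joins can then be computed upstairs. In \cite{Gaetz} the known lattice is the weak order on $S_n$. An infinite weak order is not a lattice; here we use torsion classes of a preprojective algebra. The largest biclosed subsets so produced, one for each positive system inside $\Lambda_J$, are then glued together.

Torsion classes were identified with weak order in finite type by Mizuno \cite{Mizuno}, and a connection with extended weak order was proposed by Dana, Speyer and Thomas \cite{DST}. Our steps (Definition~\ref{def:step}) adapt the brick labelling of \cite{DIRRT}, and Lemma~\ref{lem:steps}(iii) is an analogue of \cite[Thm.~1.8]{Dyer19}. A recursive computation of joins in finite weak order appears in \cite{Lim}.

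\subsection{Unipodal sets}
A set $U\subseteq\Phi^+$ is \emph{unipodal} if, whenever a maximal dihedral reflection subgroup has a root in $U$, one of its two canonical simple roots is in $U$. Coclosed sets are unipodal, and Dyer conjectured that part (c) for $\Phi^+$ extends to all unipodal sets \cite[\S2.6]{Dyer19}.

\begin{introthm}[Proven as Theorem~\ref{thm:unipodal}]
\label{intro:unipodal}
In the rank three Coxeter group with labels $3,\infty,\infty$ there is a unipodal set of six roots whose closure is not biclosed.
\end{introthm}

\subsection{Outline}
Section~\ref{sec:background} collects facts about roots. Section~\ref{sec:torsion} constructs a lattice $\cL$ of torsion classes, and Section~\ref{sec:quotient} exhibits $\B(\Phi^+)$ as a quotient of $\cL$. Theorems~\ref{intro:parabolic}, \ref{intro:classification} and \ref{intro:unipodal} are proven in Sections~\ref{sec:parabolic}, \ref{sec:classification} and \ref{sec:unipodal}. The counterexamples do not depend on Sections~\ref{sec:torsion}--\ref{sec:parabolic}.

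\section{Background on root systems}
\label{sec:background}
We use the standard geometric representation $V$, with basis $\{\alpha_s\}_{s\in S}$ and form $\langle\alpha_s,\alpha_t\rangle=-\cos(\pi/m_{st})$; see \cite{BB}. Write $\Phi_w=\Phi^+\cap w\Phi^-$. A root is \emph{between} two linearly independent roots if it is a combination of them with positive coefficients.

The \emph{depth} of $\gamma\in\Phi^+$ is $\dep(\gamma)=(\ell(s_\gamma)+1)/2$. If $\gamma\neq\alpha_s$ then $\dep(s\gamma)\leq\dep(\gamma)+1$. Every nonsimple $\gamma$ has a \emph{descent}, meaning an $s\in S$ with $\langle\alpha_s,\gamma\rangle>0$, and then $\dep(s\gamma)=\dep(\gamma)-1$ \cite[\S4.6]{BB}.

A \emph{rank two subsystem} is the set $L$ of all roots in a plane spanned by roots. We put $L^+=L\cap\Phi^+$.

\begin{prop}[Dyer \cite{Dyer90,Dyer91}]
\label{prop:rank2}
The rank two subsystems $L$ are the root systems of the maximal dihedral reflection subgroups $W_L$. Moreover:
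\begin{itemize}
\item[(i)] In angular order, $L^+$ is $a_1,\dots,a_m$ or $a_1,a_2,\dots,b_2,b_1$. Its two \emph{ends} are the canonical simple roots of $W_L$ and have nonpositive inner product. We have $s_{a_k}a_{k-1}=-a_{k+1}$ and, in the infinite case, $s_{a_k}b_j=a_{2k+j-1}$; likewise with $a$ and $b$ exchanged.
\item[(ii)] Each coset $W_Lw$ has an element $w'$ such that $\Phi_{uw'}\cap L$ is the inversion set of $u$ in $W_L$, and $u\mapsto uw'$ is strictly increasing for the Bruhat orders. In particular the ends have smaller depth than the other roots of $L^+$.
\end{itemize}
\end{prop}

Thus $B\subseteq\Phi^+$ is biclosed if and only if it meets each $L^+$ in an initial or final segment. Proposition~\ref{prop:rank2} holds in any based root system, so betweenness depends only on the Coxeter system (see also \cite[\S2.9]{Dyer19}). In particular we may rescale roots, and we may replace the roots of a reflection subgroup by its own standard root system.

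\begin{lemma}
\label{lem:signed}
Let $\Lambda$ be a closed quasipositive system. Then $\Gamma\subseteq\Lambda$ is biclosed in $\Lambda$ if and only if $R(\Gamma)\coloneqq\Gamma\cup-(\Lambda\setminus\Gamma)$ is closed.
\end{lemma}
\begin{proof}
If $R(\Gamma)$ is closed, so are $\Gamma=\Lambda\cap R(\Gamma)$ and $\Lambda\setminus\Gamma=\Lambda\cap-R(\Gamma)$. Conversely let $\Gamma$ be biclosed, and let $\gamma$ be between $\alpha\in\Gamma$ and $-\beta$, where $\beta\in\Lambda\setminus\Gamma$. If $\gamma\in\Lambda$ then $\alpha$ is between $\gamma$ and $\beta$, so $\gamma\in\Gamma$. If $-\gamma\in\Lambda$ then $\beta$ is between $\alpha$ and $-\gamma$, so $-\gamma\notin\Gamma$. The other cases are immediate.
\end{proof}

Define an action of $W$ on subsets of $\Phi^+$ by $R(w\cdot B)=wR(B)$. It preserves $\B(\Phi^+)$, by Lemma~\ref{lem:signed}. Explicitly, $s\cdot B$ is $s(B\setminus\{\alpha_s\})$ if $\alpha_s\in B$, and $sB\cup\{\alpha_s\}$ otherwise.

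\section{The lattice $\cL$}
\label{sec:torsion}

\subsection{Reflection functors}
We first unfold the Coxeter graph, following Lusztig \cite{Lusztig}. Let $Z=\prod_m\{1,\dots,m-1\}$, the product being over the finite labels $m\geq3$ which occur, and let $\mu(z)=\prod_m\sin(\pi z_m/m)$. Form a graph on $S\times Z$ as follows. If $m_{st}=\infty$, join $(s,z)$ to $(t,z)$ by two edges. If $3\leq m_{st}=m<\infty$, join $(s,z)$ to $(t,z')$ whenever $z'$ is obtained from $z$ by changing $z_m$ by $\pm1$. For $s\neq t$, the sum of $\mu(z')$ over the edges from $(s,z)$ to vertices $(t,z')$ is then $2\cos(\pi/m_{st})\mu(z)$.

A \emph{module} is a finite-dimensional module over the preprojective algebra of this graph, over a fixed field. Set
\[
\Dim M=\sum_{(s,z)}\mu(z)\dim(M_{(s,z)})\,\alpha_s\in V.
\]
Let $\cS_s$ be the category of modules supported on $\{s\}\times Z$. It is semisimple, with $|Z|$ simple objects. Let $\cX_s$ and $\cY_s$ consist of the modules with no nonzero map to, respectively from, $\cS_s$.

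Composing the reflection functors of Baumann and Kamnitzer \cite[\S2.2]{BK} at the pairwise nonadjacent vertices $(s,z)$ gives mutually inverse equivalences
\[
\Sigma_s:\cX_s\to\cY_s,\qquad\Sigma_s^*:\cY_s\to\cX_s.
\]
There are natural maps $M\to\Sigma_sM$ and $\Sigma_s^*M\to M$ with kernels and cokernels in $\cS_s$. Both equivalences act on dimension vectors by the product of the simple reflections at the $(s,z)$, so by our choice of $\mu$ they act on $\Dim$ by $s$. As $\Sigma_s$ is left exact and $\Sigma_s^*$ is right exact, counting dimensions shows that they preserve short exact sequences in $\cX_s$ and $\cY_s$.

A \emph{torsion class} $T$ is a class of modules containing $0$ and closed under quotients and extensions. Write $T^\perp$ for the modules receiving no nonzero map from $T$. Each module has a unique submodule in $T$ with quotient in $T^\perp$, its \emph{$T$-part}. Torsion classes form a complete lattice with least element $0$ and greatest element $1$; a join consists of the modules filtered by objects of the given classes. Both $\cS_s$ and $\cX_s$ are torsion classes, and $\cX_s^\perp=\cS_s$.

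Call $T$ \emph{$s$-low} if $T\subseteq\cX_s$ and \emph{$s$-high} if $T\supseteq\cS_s$. Equivalently, $T$ contains none, respectively all, of the simple objects of $\cS_s$.

\begin{lemma}
\label{lem:reflect}
There is an order isomorphism $T\mapsto sT$ from the $s$-low to the $s$-high classes, determined by $sT\cap\cY_s=\Sigma_sT$. If $T\subseteq T'$ are $s$-low, then $\Sigma_s(T'\cap T^\perp)=sT'\cap(sT)^\perp$.
\end{lemma}
\begin{proof}
A torsion pair in $\cX_s$ is a pair $(\mathcal T,\mathcal F)$ of subcategories, with no nonzero maps from $\mathcal T$ to $\mathcal F$, such that each object of $\cX_s$ has a submodule in $\mathcal T$ with quotient in $\mathcal F$. In such a pair $\mathcal T$ consists of the objects of $\cX_s$ with no nonzero map to $\mathcal F$, so it is a torsion class. Hence $T\mapsto(T,T^\perp\cap\cX_s)$ is a bijection from the $s$-low classes to these pairs. Dually, $T\mapsto(T\cap\cY_s,T^\perp)$ is a bijection from the $s$-high classes to the torsion pairs in $\cY_s$. The exact equivalence $\Sigma_s$ matches the two kinds of pairs, and both claims follow.
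\end{proof}

We denote the inverse isomorphism by $s$ as well. Then $s$ preserves the join of any nonempty family of classes which are all $s$-low or all $s$-high. Note that $s0=\cS_s$ and $s1=\cX_s$.

\subsection{Local changes}
\begin{defin}
\label{def:step}
For $\gamma\in\Phi^+$, a \emph{$\gamma$-step} is a pair $T\subseteq T'$ of torsion classes such that $T'\cap T^\perp$ has exactly $|Z|$ indecomposables up to isomorphism, each with $\Dim$ in $\R_{>0}\gamma$.
\end{defin}

\begin{lemma}
\label{lem:steps}
Let $s\in S$.
\begin{itemize}
\item[(i)] If $(T,T')$ is an $\alpha_s$-step, then $T$ is $s$-low and $T'=sT$.
\item[(ii)] If $(T,T')$ is a $\gamma$-step with $\gamma\neq\alpha_s$, then $T$ is $s$-low \textup{(}or $s$-high\textup{)} if and only if $T'$ is, and in that case $(sT,sT')$ is an $s\gamma$-step.
\item[(iii)] If $T$ is $s$-low, put $T^+=T\vee\cS_s$ and $T^-=T^+\cap\cX_s$. Then $T\subseteq T^-$, and $(T^-,T^+)$ is an $\alpha_s$-step.
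\end{itemize}
\end{lemma}
\begin{proof}
(i) Here $T'\cap T^\perp=\cS_s$. So $T$ is $s$-low and $T'$ is $s$-high. For $M\in T'$ the $T$-part and the $\cX_s$-part coincide, and so $T=T'\cap\cX_s$. If $M\in T$, the map $M\to\Sigma_sM$ shows that $\Sigma_sM\in T'$. If $M\in T'\cap\cY_s$, the image of $\Sigma_s^*M\to M$ is the $\cX_s$-part of $M$, so it lies in $T$; hence $\Sigma_s^*M\in T'\cap\cX_s=T$. Thus $\Sigma_sT=T'\cap\cY_s$.

(ii) A simple module in $T'$ but not in $T$ lies in $T'\cap T^\perp$. So $T$ and $T'$ contain the same simple objects of $\cS_s$. Now apply Lemma~\ref{lem:reflect}.

(iii) Let $M\in T^+$, with $\cX_s$-part $K$. Take a filtration of $M$ with factors in $T$ or $\cS_s$ and intersect it with $K$. Each factor $G$ is replaced by a submodule $G'$ with $G/G'\in\cS_s$. If $G\in T$ then $G'=G$, and if $G\in\cS_s$ then $G'\in\cS_s$. So $K\in T^-$. It follows that $T^+\cap(T^-)^\perp=\cS_s$.
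\end{proof}

Call $T$ \emph{$0$-pure} if for each $s$ it is $s$-low or $s$-high. Call it \emph{$(n+1)$-pure} if it is $0$-pure and every $sT$ is $n$-pure; this implies that $T$ is $n$-pure. Let $\cL$ be the set of classes which are $n$-pure for all $n$. Each $s$ acts on $\cL$ as an involution.

\begin{prop}
The set $\cL$ contains $0$, $1$ and each $\cS_s$, and is closed under arbitrary joins.
\end{prop}
\begin{proof}
By Lemma~\ref{lem:steps}(i,ii) and induction on $n$, one end of a step is $n$-pure if and only if the other is. Since $(0,s0)$ and $(s1,1)$ are steps, another induction puts $0$, $1$ and $\cS_s=s0$ in $\cL$.

We show by induction on $n$ that a nonempty join $T=\bigvee T_i$ of $n$-pure classes is $n$-pure. The case $n=0$ is clear. Let the $T_i$ be $(n+1)$-pure and fix $s$. If all $T_i$ are $s$-low, then $sT=\bigvee sT_i$ is $n$-pure. Otherwise $sT=\bigvee s(T_i\vee\cS_s)$, and it suffices to check that each term is $n$-pure. For $s$-high $T_i$ the term is $sT_i$. For $s$-low $T_i$ it is $T_i^-$, which forms a step with $T_i^+$; and $T_i^+$ is a join of two $n$-pure classes.
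\end{proof}

From now on all torsion classes belong to $\cL$. If $T\in\cL$ is $s$-low, then so do $T^+$ and $T^-=sT^+$.

\section{Extended weak order as a quotient}
\label{sec:quotient}

\subsection{Inversion sets}
Choose one descent for each nonsimple positive root. Define $\inv(T)\subseteq\Phi^+$ by induction on depth: $\alpha_s\in\inv(T)$ if and only if $T$ is $s$-high; and if $s$ is the chosen descent of $\gamma$, then $\gamma\in\inv(T)$ if and only if $s\gamma\in\inv(sT)$.

\begin{prop}
\label{prop:inv}
Let $T\subseteq T'$ be in $\cL$.
\begin{itemize}
\item[(i)] If $(T,T')$ is a $\beta$-step, then $\inv(T')=\inv(T)\sqcup\{\beta\}$.
\item[(ii)] We have $\inv(T)\subseteq\inv(T')$, and for each $\gamma$ in the difference the interval $[T,T']$ contains a $\gamma$-step.
\item[(iii)] We have $\inv(0)=\emptyset$, $\inv(1)=\Phi^+$ and $\inv(sT)=s\cdot\inv(T)$.
\end{itemize}
\end{prop}
\begin{proof}
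We check (i) and (ii) one root $\gamma$ at a time, by induction on depth. For simple $\gamma$ they follow from Lemma~\ref{lem:steps}. Otherwise let $s$ be the chosen descent.

(i) If $\beta\neq\alpha_s$, apply the inductive hypothesis to $s\gamma$ and the $s\beta$-step $(sT,sT')$. If $\beta=\alpha_s$, then $s$ exchanges $T$ and $T'$. By induction $\inv(T)$ and $\inv(T')$ agree at $s\gamma$, so they agree at $\gamma$.

(ii) If $T,T'$ are both $s$-low or both $s$-high, apply the inductive hypothesis to $s\gamma$ and $sT\subseteq sT'$, and reflect back. Otherwise $T\subseteq T^-\subseteq T^+\subseteq T'$. The two outer intervals are of the kind just treated, and the middle one does not affect $\gamma$, by (i).

(iii) By (i), $\inv(s0)=\inv(0)\sqcup\{\alpha_s\}$, and induction on depth gives $\inv(0)=\emptyset$. Similarly $\inv(1)=\Phi^+$. By (i) and (ii), $\inv(T')\setminus\inv(T)$ is the set of labels of steps in $[T,T']$. For $s$-low $T$, the map $s$ carries the steps in $[0,T]$ bijectively to those in $[\cS_s,sT]$, reflecting their labels. So $\inv(sT)=\{\alpha_s\}\cup s\inv(T)$. The $s$-high case follows because $s$ is an involution.
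\end{proof}

\begin{prop}
\label{prop:biclosed}
For $T\in\cL$, the set $\inv(T)$ is biclosed in $\Phi^+$.
\end{prop}
\begin{proof}
Any $\gamma$-step $(T_1,T_2)$ satisfies $\inv(T_2)=s_\gamma\cdot\inv(T_1)$. This follows from Lemma~\ref{lem:steps}(i) for simple $\gamma$, and in general by reflecting in a descent. Hence $R(\inv(T_1))\setminus\{-\gamma\}$ is $s_\gamma$-invariant.

Start with the chain $0\subseteq T\subseteq1$, enumerate $\Phi^+$, and use Proposition~\ref{prop:inv}(ii) to insert a $\gamma$-step $(T_\gamma,T'_\gamma)$ into the chain for each $\gamma$ in turn. Declaring $\beta\prec\gamma$ when $\beta\in\inv(T_\gamma)$ gives a total order on $\Phi^+$ in which $\inv(T)$ is an initial segment. For a rank two subsystem $L$, the invariance above and Proposition~\ref{prop:rank2}(i) give
\[
a_{k-1}\prec a_k\iff a_k\prec a_{k+1},\qquad b_j\prec a_k\iff a_{2k+j-1}\prec a_k,
\]
and the same with $a,b$ exchanged. So $\prec$ restricts on $L^+$ to the angular order or its reverse.
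\end{proof}

\subsection{Joins and top elements}
\begin{prop}
\label{prop:join}
If $T=\bigvee T_i$ in $\cL$, then $\inv(T)=\ol{\bigcup\inv(T_i)}$.
\end{prop}
\begin{proof}
The inclusion $\supseteq$ follows from Propositions~\ref{prop:inv} and \ref{prop:biclosed}. For the other we show, by induction on depth and for all families at once, that each $\gamma\in\inv(T)\setminus\bigcup\inv(T_i)$ is between two roots of $\inv(T)$ of smaller depth.

A join of $s$-low classes is $s$-low, so $\gamma$ is not simple. Let $s$ be a descent of $\gamma$, and let $L$ be the rank two subsystem containing $\alpha_s$ and $\gamma$. One end of $L^+$ is $\alpha_s$; call the other $b$. Then $\gamma$ is between $\alpha_s$ and $b$, both have smaller depth, and any biclosed set containing $\gamma$ but not $\alpha_s$ contains $b$.

Suppose $T$ is $s$-high. If $\gamma\in\inv(T_i^+)$ for some $s$-low $T_i$, then $\gamma\in\inv(T_i^-)$, so $b\in\inv(T_i^-)$. Then $\alpha_s,b\in\inv(T)$ and we are done. Otherwise we may replace each $T_i$ by $T_i\vee\cS_s$.

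We may therefore assume that the $T_i$ are all $s$-high or all $s$-low, so that $sT=\bigvee sT_i$. By induction $s\gamma$ is between roots $\beta_1,\beta_2\in\inv(sT)$ of depth less than $\dep(\gamma)-1$. If neither is $\alpha_s$, then $s\beta_1$ and $s\beta_2$ are as required. If $\beta_1=\alpha_s$, then $\alpha_s\notin\inv(T)$, so $b\in\inv(T)$. Also $s\beta_2$ is between $\alpha_s$ and $\gamma$. So $\gamma$ is between $s\beta_2$ and $b$.
\end{proof}

For a closed set $C\subseteq\Phi^+$, define
\[
\Top(C)\coloneqq\bigvee\{T\in\cL\mid\inv(T)\subseteq C\}.
\]
This map is order preserving, and $\inv(\Top(C))\subseteq C$ by Proposition~\ref{prop:join}.

\begin{theorem}
\label{thm:top}
If $B$ is biclosed in $\Phi^+$, then $\inv(\Top(B))=B$. Hence $\inv$ presents $\B(\Phi^+)$ as a join-semilattice quotient of $\cL$, and $\Top(B)$ is the top element of the class over $B$.
\end{theorem}
\begin{proof}
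It suffices to find, for each $\gamma\in B$, a class $T$ with $\gamma\in\inv(T)\subseteq B$. We use induction on depth, for all $B$ at once. For $\gamma=\alpha_s$ take $\cS_s$. Otherwise let $s$ be a descent, and choose $T$ with $s\gamma\in\inv(T)\subseteq s\cdot B$. If $\alpha_s\in s\cdot B$, replace $T$ by $T\vee\cS_s$; the inclusion persists by Proposition~\ref{prop:join}. Now $\inv(T)$ and $s\cdot B$ agree at $\alpha_s$, so $\gamma\in\inv(sT)\subseteq B$.
\end{proof}

\begin{cor}
\label{cor:largest}
The closure of a union of biclosed subsets of $\Phi^+$ is biclosed. Every closed $C\subseteq\Phi^+$ contains a largest set biclosed in $\Phi^+$, namely $\inv(\Top(C))$.
\end{cor}

\section{Standard parabolic sets}
\label{sec:parabolic}
Fix $J\subseteq S$, and put $\Lambda=\Lambda_J$ and $N=\Phi^+\setminus\Phi_J$. A root between a root of $N$ and a root of $\Lambda$ lies in $N$. For $w\in W_J$ let
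\[
P_w\coloneqq w\Phi^+=N\cup(\Phi_J\cap w\Phi^+)\subseteq\Lambda.
\]

\begin{theorem}
\label{thm:reduction}
Let $U$ be coclosed in $\Lambda$. If $\ol{U\cap P_w}$ is biclosed in $P_w$ for every $w\in W_J$, then $\ol U$ is biclosed in $\Lambda$.
\end{theorem}

Three lemmas precede the proof. Put $C=\ol U$.

\begin{lemma}
\label{lem:orthogonal}
If $\pm\beta\in\Lambda\setminus U$, then $s_\beta C=C$. If moreover $\beta\notin C$ and $\pm\gamma\in C$, then $\langle\beta,\gamma\rangle=0$.
\end{lemma}
\begin{proof}
A closed set containing $\pm\beta$ is stable under $s_\beta$. This applies to $\Lambda$ and to $\Lambda\setminus U$, so $U$ and $C$ are stable too. In the second statement $C$ contains $\pm\gamma$ and $\pm s_\beta\gamma$, hence all roots in their span. That span contains $\beta$ unless $\langle\beta,\gamma\rangle=0$.
\end{proof}

\begin{lemma}
\label{lem:levi}
The set $\Phi_J\setminus C$ is closed.
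\end{lemma}
\begin{proof}
Suppose $\gamma\in C$ is between $\beta_1,\beta_2\in\Phi_J\setminus C$. Since $\beta_1$ is between $\gamma$ and $-\beta_2$, we have $-\beta_2\notin C$; similarly $-\beta_1\notin C$. The closed set $\Lambda\setminus U$ thus contains $\pm\beta_1$ and $\pm\beta_2$, and so $\pm\gamma$. By Lemma~\ref{lem:orthogonal}, $-\gamma=s_\gamma\gamma\in C$, and then $\gamma$ is orthogonal to both $\beta_1$ and $\beta_2$. This contradicts $\langle\gamma,\gamma\rangle=1$.
\end{proof}

By Corollary~\ref{cor:largest}, translated by $w$, there is a largest set $B_w\subseteq C\cap P_w$ which is biclosed in $P_w$. Lemma~\ref{lem:levi} shows that $C\cap P_w\cap\Phi_J$ is biclosed in $P_w$, so it is contained in $B_w$.

\begin{lemma}
\label{lem:transport}
If $\pm\gamma\in C$, then $B_w\cap N=B_{s_\gamma w}\cap N$ for all $w\in W_J$.
\end{lemma}
\begin{proof}
First let $s\in J$ and $\alpha=w\alpha_s$, so that $P_{ws}=(P_w\setminus\{\alpha\})\cup\{-\alpha\}$, and assume that $C$ contains $\alpha$ or $-\alpha$. If $\alpha\in C$, then $\alpha\in B_w$ and we put $B=B_w\setminus\{\alpha\}$. Otherwise we put $B=B_w\cup\{-\alpha\}$. In both cases $B\subseteq C$, and $B$ is biclosed in $P_{ws}$ by Lemma~\ref{lem:signed}. So $B_w\cap N\subseteq B_{ws}\cap N$, and equality holds by symmetry.

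Now write $s_\gamma w=ws_1\cdots s_k$ with $s_i\in J$ and $k$ minimal. Each root $\beta_i=ws_1\cdots s_{i-1}\alpha_{s_i}$ lies in $P_w\setminus s_\gamma P_w$, so it is not orthogonal to $\gamma$. By Lemma~\ref{lem:orthogonal}, $C$ contains $\beta_i$ or $-\beta_i$. So the first paragraph applies at each of the $k$ stages.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:reduction}]
Fix $w\in W_J$ and let $X=(B_w\cap N)\cup(C\cap\Phi_J)$. The hypothesis gives $U\cap P_w\subseteq B_w$, so $U\subseteq X\subseteq C$. We claim that $X$ is closed. The only case needing an argument is that of a root $\delta$ between $\gamma\in C\cap\Phi_J$ and $\beta\in B_w\cap N$. Then $\delta\in N$, and there are three possibilities.
\begin{itemize}
\item If $\gamma\in P_w$, then $\gamma\in B_w$, and so $\delta\in B_w$.
\item If $-\gamma\in P_w\setminus C$, then $\beta$ is between $\delta$ and $-\gamma\notin B_w$. As $B_w$ is coclosed in $P_w$, we get $\delta\in B_w$.
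\item If $-\gamma\in P_w\cap C$, then $\gamma\in B_{s_\gamma w}$. By Lemma~\ref{lem:transport}, $\beta\in B_{s_\gamma w}$ as well. So $\delta\in B_{s_\gamma w}\cap N=B_w\cap N$.
\end{itemize}
Thus $X=C$, and so $C\cap P_w=B_w$ is biclosed in $P_w$ for every $w\in W_J$. Two roots of $\Lambda\setminus C$ either both lie in $\Phi_J$ or both lie in some $P_w$. With Lemma~\ref{lem:levi}, this shows that $\Lambda\setminus C$ is closed.
\end{proof}

\begin{theorem}
\label{thm:parabolic}
Parts \textup{(a)}, \textup{(b)} and \textup{(d)} of Conjecture~\ref{conj} hold for $\Lambda_J$.
\end{theorem}
\begin{proof}
Let $U$ be a union of biclosed subsets of $\Lambda_J$. Then $U$ is coclosed, and $U\cap P_w$ is a union of biclosed subsets of $P_w$. By Corollary~\ref{cor:largest} and Theorem~\ref{thm:reduction}, $\ol U$ is biclosed, so it is the join. Complementation reverses the order, and (a) follows. For any $U\subseteq\Lambda_J$ the set $N\cup\ol{U\cap\Phi_J}$ is closed, which gives (d). Finally $\tau$ is $W_J$-equivariant and commutes with complements. It preserves joins by (d), and by (a) for $\Lambda_J$ and for $\Phi_J$. This gives (b).
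\end{proof}

\section{Arbitrary quasiparabolic sets}
\label{sec:classification}
Call a Coxeter system \emph{bad} if it has a closed quasipositive system $\Lambda$ for which $\B(\Lambda)$ is not a lattice.

\begin{theorem}
\label{thm:classification}
If every irreducible component of $W$ is finite or infinite dihedral, then Conjecture~\ref{conj} holds for all quasiparabolic $\Lambda$. Otherwise $W$ is bad.
\end{theorem}

\subsection{Finite and dihedral groups}
The next lemma is stated as known in \cite[\S2.8]{Dyer19}; we include a proof.

\begin{lemma}
\label{lem:finite}
If $W$ is finite and $U$ is coclosed in $\Phi^+$, then $\ol U$ is biclosed.
\end{lemma}
\begin{proof}
Let $\Phi_w$ be the largest biclosed subset of $\ol U$. Suppose $U\not\subseteq\Phi_w$, and choose $\gamma\in U\setminus\Phi_w$ minimizing $\ell(s_\gamma w)$. Since $\gamma\in\Phi_{s_\gamma w}$, we get a contradiction if we show that $\Phi_{s_\gamma w}\cap L\subseteq\ol U$ for each rank two subsystem $L\ni\gamma$.

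As $U$ is coclosed, we may number $L^+$ so that $\gamma=a_k$ and $a_1,\dots,a_k\in U$. If $a_m\in\ol U$, then $L^+\subseteq\ol U$. Otherwise $k<m$ and $\Phi_w\cap L=\{a_1,\dots,a_j\}$ with $j<k$. Write $w=uw'$ as in Proposition~\ref{prop:rank2}(ii), so that $u$ has length $j$ in $W_L$. The element $s_{a_{j+1}}u$ has length $j+1$ and lies below all longer elements of $W_L$. By minimality, $s_\gamma u$ has length $j+1$ too. The only elements of that length are $s_{a_{j+1}}u$ and $s_{a_m}u$. So $k=j+1$ and $\Phi_{s_\gamma w}\cap L=\{a_1,\dots,a_k\}\subseteq U$.
\end{proof}

\begin{proof}[Proof of the first half of Theorem~\ref{thm:classification}]
No root is between roots from different components, so we may take $W$ irreducible.

We note that a closed set $\Lambda\supseteq\Phi^+$ is standard parabolic. Indeed, if $-\gamma\in\Lambda$ and $\gamma$ is between positive roots $\beta,\beta'$, then $-\beta,-\beta'\in\Lambda$. Induction on depth then gives $\Lambda=\Lambda_J$ with $J=\{s\mid-\alpha_s\in\Lambda\}$.

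Let $W$ be finite and choose $w$ maximizing $|\Lambda\cap w\Phi^+|$. Then $\Lambda$ contains the simple roots of $w\Phi^+$, so it is conjugate to some $\Lambda_J$. Apply Theorems~\ref{thm:reduction} and \ref{thm:parabolic} and Lemma~\ref{lem:finite}.

Let $W$ be infinite dihedral. If $\Lambda$ is quasipositive, it is linearly ordered by angle and its closed subsets are the intervals, so the conjecture is immediate. Otherwise, after conjugating, $\Lambda$ contains $\pm\alpha_s$ for some $s$. It then contains $\Phi^+$ or $\Phi^-$, and Theorems~\ref{thm:reduction} and \ref{thm:parabolic} apply to $\pm\Lambda$.
\end{proof}

\subsection{Reduction to rank three}
\begin{lemma}
\label{lem:inherit}
Let $f$ be a linear functional on $V$. If the reflection subgroup with root system $\Phi\cap\ker f$ is bad, then so is $W$. In particular, $W$ is bad if one of its standard parabolic subgroups is.
\end{lemma}
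\begin{proof}
Let $\Lambda'$ be a closed quasipositive system of $\Phi\cap\ker f$. Then $\Lambda=\Lambda'\cup\{\beta\in\Phi\mid f(\beta)>0\}$ is one of $\Phi$, and $\B(\Lambda')$ is the interval $[\emptyset,\Lambda']$ of $\B(\Lambda)$.
\end{proof}

This lemma does not require finite rank.

\begin{lemma}
\label{lem:rank3}
If all infinite irreducible Coxeter groups of rank three are bad, then so is every infinite irreducible $W$ of finite rank at least three.
\end{lemma}
\begin{proof}
Since $W$ is infinite, it has independent roots $\alpha,\beta$ with $|\langle\alpha,\beta\rangle|\geq1$ \cite{BH}. Since $W$ is irreducible of rank at least three, some root $\gamma$ is neither in their span nor orthogonal to it. Let $\Psi$ be the set of roots in the span of $\alpha,\beta,\gamma$. It is the root system of an infinite irreducible reflection subgroup $W'$. As $\Phi$ is countable, $\Psi=\Phi\cap\ker f$ for some $f$, so it suffices to show that $W'$ is bad.

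The canonical simple roots of $W'$ are positive and have pairwise nonpositive inner products \cite{Dyer90}. If there are three of them, we are done. Otherwise four of them are linearly dependent. This gives a nonzero vector $\nu$ which is a positive combination of each of two disjoint subsets of the four, so $\langle\nu,\nu\rangle\leq0$. The smaller subset must then be a pair with inner product at most $-1$, so $W'$ has a label $\infty$. Adjoining a neighbouring generator gives an infinite irreducible standard parabolic subgroup of $W'$ of rank three. Now apply Lemma~\ref{lem:inherit}.
\end{proof}

In rank three we will construct $\Gamma_1,\Gamma_2,\Delta_1,\Delta_2\in\B(\Lambda)$ with all $\Gamma_i\cap\Delta_j=\emptyset$, such that
\begin{equation}
\label{eq:obstruction}
\text{no }\Gamma\in\B(\Lambda)\text{ contains }\Gamma_1\cup\Gamma_2\text{ and avoids }\Delta_1\cup\Delta_2.
\end{equation}
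Then $\Gamma_1$ and $\Gamma_2$ have no join, since a join would lie below both upper bounds $\Lambda\setminus\Delta_j$.

\subsection{Affine groups}
\begin{prop}
\label{prop:affine}
The irreducible affine Coxeter groups of rank three are bad.
\end{prop}
\begin{proof}
After rescaling, $\Phi=\Phi_0+\mathbb Z\delta$, where $\Phi_0$ has type $A_2$, $B_2$ or $G_2$ and simple roots $\beta_1,\beta_2$. Take $\Lambda=\Phi_0^++\mathbb Z\delta$. A root of $\beta_i+\mathbb Z\delta$ can be between two roots of $\Lambda$ only if both lie in $\beta_i+\mathbb Z\delta$. So the following sets are biclosed in $\Lambda$:
\[
\Gamma_1=\beta_1+\mathbb Z_{\geq0}\delta,\quad\Delta_1=\beta_1+\mathbb Z_{<0}\delta,\quad
\Gamma_2=\beta_2+\mathbb Z_{\leq0}\delta,\quad\Delta_2=\beta_2+\mathbb Z_{>0}\delta.
\]
The root $\beta_1+\beta_2=(\beta_1-\delta)+(\beta_2+\delta)$ lies in both $\ol{\Gamma_1\cup\Gamma_2}$ and $\ol{\Delta_1\cup\Delta_2}$, which gives \eqref{eq:obstruction}.
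\end{proof}

\subsection{Hyperbolic groups}
Let $W$ be irreducible of rank three, and neither finite nor affine. The form has signature $(2,1)$, and $W$ is generated by the reflections in the sides of a triangle in $\mathbb H^2$, possibly with ideal vertices. Each root $\beta$ is a unit normal vector to a wall of the resulting tiling. The following lemma is a corner count of the kind used in Cauchy's rigidity theorem.

\begin{lemma}
\label{lem:four}
Let $R$ be a closed quasipositive system. Suppose that four pairwise disjoint walls bound a convex region of $\mathbb H^2$, and let $\beta_1,\dots,\beta_4$ be their outward normal roots in cyclic order. Then we cannot have $\beta_1,\beta_3\in R$ and $\beta_2,\beta_4\notin R$.
\end{lemma}
\begin{proof}
Suppose we do. In the region choose a triangle with a side on each of the four walls, and let $P$ be the intersection of all half-planes bounded by walls which contain these triangles. It is a convex polygon made of finitely many triangles, say $F$ of them, with $V_i$ interior vertices and $V_b$ boundary vertices (ideal ones included). Euler's formula gives $F=2V_i+V_b-2$.

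Mark a side of a triangle $+$ or $-$ according as its outward normal root lies in $R$ or not. An interior edge receives opposite marks from its two triangles. Call a corner of a triangle \emph{uniform} if its two sides have the same mark. Each triangle has a uniform corner.

Since $R$ is closed, a uniform corner determines $R$ on the rank two subsystem of its vertex: it is the positive system of that corner, or its negative. So two distinct uniform corners at a vertex are opposite each other. Hence an interior vertex has at most two uniform corners in $P$, and a boundary vertex has at most one. If the two boundary edges at a vertex have different marks, the number of uniform corners there is even, hence zero. This happens at no fewer than four vertices. Therefore $F\leq2V_i+V_b-4$, a contradiction.
\end{proof}

\begin{prop}
\label{prop:hyperbolic}
The group $W$ is bad.
\end{prop}
\begin{proof}
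The group $W$ is word-hyperbolic and not virtually cyclic, so it has a nonzero homogeneous quasimorphism \cite{EF}. Choose an element on which this is nonzero and let $g$ be its square. Then $g$ preserves orientation, has infinite order, and is not conjugate to $g^{-1}$. A parabolic element lies in the dihedral stabilizer of an ideal vertex and is conjugate to its inverse. So $g$ is a hyperbolic translation. No wall is perpendicular to its axis, since the reflection in such a wall would invert $g$.

Choose coordinates $(p,x,y)$ on $V$ in which the quadratic form is $p^2-xy$, the plane $\mathbb H^2$ has $x>0$, and the axis is $p=0$. The wall of $\beta$ crosses the axis if and only if $|p(\beta)|<1$, and it is perpendicular to the axis if and only if $p(\beta)=0$. The crossing walls form finitely many $\langle g\rangle$-orbits, and $g$ preserves $p$. So $|p|$ is bounded below on $\Phi$ by a positive constant. Since $xy=p^2-1$ on $\Phi$, there is an $M>1$ with $|xy|<M^2p^2$ on $\Phi$.

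Let $\Lambda=\{\beta\in\Phi\mid p(\beta)>0\}$, a closed quasipositive system. Define subsets of $\Lambda$ by
\[
\Gamma_1:\ x>Mp,\qquad\Gamma_2:\ x<-Mp,\qquad\Delta_1:\ y>Mp,\qquad\Delta_2:\ y<-Mp.
\]
They are cut out by half-spaces, so they are biclosed in $\Lambda$, and $\Gamma_i\cap\Delta_j=\emptyset$ by the choice of $M$.

Suppose $\Gamma$ violates \eqref{eq:obstruction}, and let $R=R(\Gamma)$, which is closed by Lemma~\ref{lem:signed}. The boundary of $\mathbb H^2$ is parametrized by the null vectors $(p,x,y)=(t,1,t^2)$. Walls accumulate at every boundary point, because $W$ has finite covolume. So we can choose four pairwise disjoint small walls whose outward normal roots $\beta_1,\dots,\beta_4$ are as close as we like in direction to the null vectors with
\[
t=-2M,\quad-\tfrac1{2M},\quad\tfrac1{2M},\quad2M.
\]
Then $-\beta_1\in\Delta_2$, $-\beta_2\in\Gamma_2$, $\beta_3\in\Gamma_1$ and $\beta_4\in\Delta_1$. So $\beta_1,\beta_3\in R$ and $\beta_2,\beta_4\notin R$, contradicting Lemma~\ref{lem:four}.
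\end{proof}

The second half of Theorem~\ref{thm:classification} now follows from Lemmas~\ref{lem:inherit} and \ref{lem:rank3} and Propositions~\ref{prop:affine} and \ref{prop:hyperbolic}.

\section{Closures of unipodal sets}
\label{sec:unipodal}
Let $S=\{s_1,s_2,s_3\}$ with $m_{12}=3$ and $m_{13}=m_{23}=\infty$. Write $x=(x_1,x_2,x_3)$ for $\sum x_i\alpha_i$; roots have integer coordinates. Let
\[
U=\{\alpha_2,\ \alpha_3,\ (0,2,1),\ (3,0,2),\ (1,5,2),\ (8,5,2)\}.
\]

\begin{theorem}
\label{thm:unipodal}
The set $U$ is unipodal, but $\ol U$ is not coclosed in $\Phi^+$.
\end{theorem}
\begin{proof}
For each root of $U$ we list the rank two subsystems in which it is not an end. Simple roots are always ends. A simple reflection $s$ permutes the subsystems not containing $\alpha_s$ and preserves their angular orders. So the list for $\gamma$ is computed recursively from the list for $s\gamma$, where $s$ is a descent. Describing each subsystem by its ends, we obtain:
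\[
\begin{array}{l|l}
(0,2,1)=s_2\alpha_3&\{\alpha_2,\alpha_3\}\\
(3,0,2)=s_1s_3\alpha_1&\{\alpha_1,\alpha_3\}\\
(1,5,2)=s_2s_3\alpha_1&\{\alpha_2,(1,0,2)\},\ \{(1,1,0),(0,2,1)\}\\
(8,5,2)=s_1s_2s_3\alpha_1&\{\alpha_1,(1,5,2)\},\ \{(1,1,0),(3,0,2)\},\ \{\alpha_2,(4,2,1)\}
\end{array}
\]
Each pair meets $U$, so $U$ is unipodal.

Let $\epsilon=s_2s_1\alpha_3=(2,4,1)$. The root $s_1\epsilon=(4,4,1)$ is between $(8,5,2)$ and $\alpha_2$, so it lies in $\ol U$. It is also between $\alpha_1$ and $\epsilon$. It therefore suffices to find a closed set $C\supseteq U$ containing neither $\alpha_1$ nor $\epsilon$.

Put $f=2x_2-x_1-5x_3$, $g=x_1-2x_3$ and $h=x_1-2x_2+6x_3$. Then
\[
\langle x,x\rangle=f^2+\tfrac34(g^2-h^2),\qquad f+h=x_3.
\]
On roots, $3(h^2-g^2)=4(f^2-1)$. So $f\neq0$ and $|h|\geq|g|$. A positive root with $f<0$ has $h>0$. A positive root with $f>0>h$ has $|h|\leq f$, hence $f^2+3g^2\leq4$, and so it is $\alpha_2$ or $(1,1,0)$. Define
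\[
H=\{x\in\Phi^+\mid x_1\leq4x_3,\ 2x_1\leq2x_2+3x_3\},\qquad K=\{x\in\Phi^+\mid f>0,\ g\geq0,\ h\geq0\},
\]
and $C=H\setminus K$. One checks that $U\subseteq C$, that $\epsilon\in K$, and that $\alpha_1,(1,1,0)\notin H$. A root of $C$ with $f>0$ is therefore either $\alpha_2$, or has $g<0<h$.

As $H$ is closed, it remains to rule out $x=\lambda y+\mu z\in K$ with $y,z\in C$ distinct and $\lambda,\mu>0$. We may assume $f(y)>0$.

Suppose first that $y=\alpha_2$. Then $g(z)=g(x)/\mu\geq0$, so $f(z)<0$. Since $0\leq g(x)\leq h(x)<x_3$, the root $z$ is a positive multiple of some $(X,Y,1)$ with $2\leq X<3$. The conditions $z\in H$ and $f(z)<0$ put $(X,Y)$ in the quadrilateral with vertices $(2,\frac12)$, $(3,\frac32)$, $(3,4)$, $(2,\frac72)$. The quadratic form at $(X,Y,1)$ equals $X^2-XY+Y^2-2X-2Y+1$. This function is convex, and its values at those vertices are $-\frac34,-\frac54,0,-\frac34$. This contradicts $\langle z,z\rangle=1$.

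Now suppose $y\neq\alpha_2$, so that $h(y)\geq-g(y)\geq1$. Then $g(z)>0$, so $f(z)\leq-1$ and $h(z)\geq g(z)$. Hence
\[
c\coloneqq-\langle y,z\rangle=-f(y)f(z)+\tfrac34\bigl(h(y)h(z)-g(y)g(z)\bigr)\geq f(y)+\tfrac32g(z).
\]
Since $\langle x,x\rangle>0$, one of $\langle x,y\rangle=\lambda-\mu c$ and $\langle x,z\rangle=\mu-\lambda c$ is positive. In the first case $g(x)\leq\mu g(z)-\lambda<0$. In the second case $f(x)\leq\lambda f(y)-\mu<0$. Either contradicts $x\in K$.
\end{proof}

\end{document}
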